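\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}
\swapnumbers

\def\re{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\ve{\varepsilon}
\def\la{\lambda}
\def\ka{\kappa}
\def\si{\sigma}
\def\id{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\RE}{Re}

\theoremstyle{plain}
\newtheorem{Theorem}{\bf Theorem}[section]
\newtheorem{Lemma}[Theorem]{\bf Lemma}
\newtheorem{Corollary}[Theorem]{\bf Corollary}
\newtheorem{Proposition}[Theorem]{\bf Proposition}
\newtheorem{claim}[Theorem]{\it Claim}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{\bf Remark}

\title{Convex Energy Levels without Elliptic Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip +3pt

\begin{abstract}
We construct a $C^\infty$ area preserving diffeomorphism of the 2-sphere
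all of whose periodic points are hyperbolic. We then obtain a smooth
strictly convex hypersurface in $\re^4$ all of whose closed characteristics
are hyperbolic, and a Finsler metric on the 2-sphere all of whose closed
geodesics are hyperbolic. This disproves the conjecture that every compact
convex energy level has an elliptic closed orbit. The main tool is a method
for making a self-similar cascade of nested islands smooth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

An old problem in conservative dynamics asks whether a system on a sphere
must have a linearly stable periodic orbit. It goes back to Poincar\'e's
work~\cite{Poi} on geodesics of convex surfaces. Its best known form is the
conjecture, usually attributed to Ekeland, that every compact strictly convex
hypersurface of $\re^{2n}$ has an {\it elliptic} closed characteristic, that
is, one with all its Floquet multipliers on the unit circle.
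See \cite{Eke} and \cite{AM}.

The conjecture was proved by Ekeland~\cite{Eke} under a pinching condition on
the curvature, by Dell'Antonio, D'Onofrio and Ekeland~\cite{DDE} for centrally
symmetric hypersurfaces, and by Long and Zhu~\cite{LZ} when there are finitely
many closed characteristics. Abreu and Macarini~\cite{AM} extended the
symmetric case to dynamically convex Reeb flows. Elliptic orbits can be created
by a $C^1$ small perturbation of any area preserving diffeomorphism of $S^2$
(Newhouse~\cite{New}), and by a $C^2$ small perturbation of any Riemannian
metric on $S^2$ (Contreras and Oliveira~\cite{CO}). In the other direction, the
examples of Katok~\cite{Kat} and Donnay~\cite{Don} are hyperbolic almost
everywhere, but they retain degenerate periodic orbits. Asaoka and
Shibata~\cite{AS} have recently shown that positive hyperbolic orbits cannot be
avoided by a nondegenerate area preserving map with infinitely many periodic
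points.

The problem also arises in the topological theory of invariant manifolds. By
the accumulation lemma of Mather~\cite{Mat}, extended by Oliveira and
Contreras~\cite{OC}, a branch of a saddle cannot cross an invariant continuum.
One is led to study the dynamics inside each complementary domain of such a
continuum, and then inside the smaller domains which appear there.
Compare~\cite{OC2}. It is natural to expect an elliptic point somewhere in this
nest of islands.

Here we show that there need not be one. In Theorem~\ref{disk} and
Corollary~\ref{sphere} we obtain $C^\infty$ area preserving diffeomorphisms of
the disk and of the sphere whose periodic points are all hyperbolic. Our main
result is Theorem~\ref{main}. It gives a $C^\infty$ strictly convex hypersurface
of $\re^4$ whose closed characteristics are all hyperbolic, so the conjecture is
false for $n=2$. It also gives a Finsler metric on $S^2$ whose closed geodesics
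are all hyperbolic. We know of no earlier Reeb flow on $S^3$ with this property,
convex or not.

In \S\ref{model} we build a period tripling cascade whose periodic orbits are
hyperbolic. Its pieces come from Katok's slowing down of a toral
automorphism~\cite{Kat} and from a blow up of the kind used by Berger and
Turaev~\cite{BT}. The limit of the cascade is not differentiable. Cascades were
used by Bowen and Franks~\cite{BF} and by Franks and Young~\cite{FY} to get $C^1$
and $C^2$ diffeomorphisms of $S^2$ without sinks or sources. The $C^\infty$
example of Gambaudo, van Strien and Tresser~\cite{GST} relies on strong
dissipation, which is not available to us.

To gain smoothness, in \S\ref{words} we write a map with very small support as a
short word in one fixed map $g$ and maps very close to the identity.
Approximation by shears appears in Turaev~\cite{Tur}, the amplification of small
perturbations by a saddle in \cite{GTS} and \cite{BT}, and the use of commutators
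to shorten words in \cite{CF} and \cite{Avi}. In \S\ref{smoothing} we distribute
the letters of such a word along the orbit of an island. The letters $g$ are not
small, but they lie in a row, and the whole row is again a short word one level
higher in the cascade. In this way all the large letters disappear, except for
those of the first level.

Convexity limits how fast a flow can turn backwards. In \S\ref{block} we place
copies of the disk example inside a linked twist map which needs only half a
backward turn. In \S\ref{final} we insert this map along one orbit of a periodic
flow.

Our examples have saddle connections. They do not decide whether elliptic orbits
exist for $C^\infty$ generic systems. The Riemannian and the real analytic
versions of the problem also remain open.

\section{Notation and definitions}

All maps and Hamiltonians are $C^\infty$. We write $uv$ for $u\circ v$ and
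$[u,v]=uvu^{-1}v^{-1}$. The Hamiltonian vector field is defined by
$i_{X_H}\omega=dH$, so $X_H=(H_y,-H_x)$ on $\re^2=\C$. A periodic orbit is
{\it hyperbolic} if its transverse linear return map has no eigenvalue of modulus
one. Negative eigenvalues are allowed.

Let $D$ be the closed unit disk, $D^\circ$ its interior and
$Q(\rho)=\,]-\rho,\rho[^2$. Let $\mathcal D$ be the group of compactly supported
area preserving diffeomorphisms of $\re^2$. We denote the $C^r$ norm by
$\|\cdot\|_r$, and put
$$
|u|_r=\|u-\id\|_r,\qquad u^{[\rho]}(z)=\rho\,u(z/\rho).
$$
Thus $|u^{[\rho]}|_r\le\rho^{-r}|u|_r$ for $\rho\le1$. We use two standard
consequences of the theorems of Smale~\cite{Sma} and Moser~\cite{Mos}.
\begin{itemize}
\item[(S)] An element of $\mathcal D$ supported in $D^\circ$ is the time one map
of a time dependent Hamiltonian with compact support in $D^\circ$.
\item[(M)] Given two compact connected planar surfaces with the same area, an
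orientation and area preserving identification between the germs of their
boundaries extends to an area preserving diffeomorphism.
\end{itemize}

A {\it cone} in a plane is a pair of opposite closed sectors of angle less than
$\pi$. A linear map sends a cone {\it strictly} into another if it sends its
nonzero vectors to the interior of the other. A matrix of determinant one which
sends a cone strictly into itself is hyperbolic. Our cone fields need not be
continuous. The following computation is Katok's~\cite{Kat}.

\begin{Lemma}\label{katok}
Let $\psi$ be positive and nondecreasing. The vector field
$\psi(x^2+y^2)\,(x,-y)$ is the Hamiltonian vector field of $xy$ for the form
$dx\wedge dy/\psi$. The solutions $(u,v)$ of its variational equation satisfy
$$
\tfrac{d}{dt}(u^2-v^2)\ge 2\psi\,(u^2+v^2).
$$
In particular its flow sends the cone $|v|\le|u|$ strictly into itself.
\end{Lemma}

\begin{proof}
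We have $\dot u=\psi u+2\psi'x(xu+yv)$ and $\dot v=-\psi v-2\psi'y(xu+yv)$. Hence
$u\dot u-v\dot v=\psi(u^2+v^2)+2\psi'(xu+yv)^2$.
\end{proof}

On $(\re^2-\{0\})/\pm1$ use the coordinates $I=c\,(x^2+y^2)$, with $c>0$, and
$\theta=2\arg(x+iy)$. The vector field $(x,-y)$ becomes
\begin{equation}\label{neck}
\dot I=2I\cos\theta,\qquad \dot\theta=-2\sin\theta .
\end{equation}
To {\it blow up} the origin is to add the circle $I=0$. Equations \eqref{neck}
define a flow $L^\tau$ for all real $I$, with Hamiltonian $2I\sin\theta$ for
$dI\wedge d\theta$. It commutes with the maps $(I,\theta)\mapsto(cI,\pm\theta)$,
$c\ne0$. For $\tau>0$ the only periodic points of $L^\tau$ on $I=0$ are two
hyperbolic fixed points.

Near a round circle with center $z_0$ and radius $\rho$ we define $L^\tau$ using
the coordinates $z=z_0+\rho\sqrt{1-2I}\,e^{-i\theta}$, in which the area form is
$\rho^2dI\wedge d\theta$. One of the maps $(I,\theta)\mapsto(cI,\pm\theta)$
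identifies a blow up with any chosen side of the circle, preserving the area form
and $L^\tau$. We call it the {\it standard germ}. Finally, fix a Hamiltonian on
$D$ equal to $2I\sin\theta$ near $\partial D$, and denote its flow by
$\Lambda^\tau$.

\section{A self-similar cascade.}\label{model}

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with
eigenvalues $e^{\pm\nu}$, $\nu>0$. Let $\Phi_0=\Lambda^\nu$, $\ka=\frac15$ and
$$
D^0=\ka D,\qquad D^1=D^0+\tfrac12,\qquad D^2=D^0-\tfrac12 .
$$
Let $\Sigma$ be $D$ minus the interiors of these three disks.

\begin{Proposition}\label{sea}
There is an area preserving diffeomorphism $\Phi_1$ of $D$ such that:
\begin{enumerate}
\item $\Phi_1=L^\nu$ near $\partial D$.
\item $\Phi_1$ translates $D^2$ onto $D^1$ and $D^1$ onto $D^0$, and
$\Phi_1=\Phi_0^{[\ka]}-\frac12$ on $D^0$.
\item The interior of $\Sigma$ has a strictly invariant cone field. Near
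$\partial D$, seen as a blow up, it is the cone field of Lemma~\ref{katok}.
\end{enumerate}
In particular all the periodic points of $\Phi_1$ in $\Sigma$ are hyperbolic.
\end{Proposition}

\begin{proof}
Let $A$ act on $\T^2$. Use orthonormal coordinates $(x,y)$ in which it is the
time one map of $\nu\,(x,-y)$. The fixed points of $-\id$ are $0$ and three points
which form an $A$-orbit $q_2\mapsto q_1\mapsto q_0\mapsto q_2$.

Take a small $r_0$ and a nondecreasing $\psi$ equal to $\nu/3$ near $0$ and to
$\nu$ on $[r_0^2,\infty[$. Let $\varphi$ be the time one map of the vector field
in Lemma~\ref{katok}. Then $\varphi(z)=Az$ for $|z|\ge e^\nu r_0$. Replace $A$ near
each $q_i$ by $q_i+z\mapsto Aq_i+\varphi(z)$. The resulting diffeomorphism
commutes with $-\id$ and strictly preserves the cone $|v|\le|u|$. It preserves the
area form equal to $dx\wedge dy/\psi$ near the $q_i$ and to $dx\wedge dy/\nu$
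elsewhere.

Pass to the quotient by $\pm\id$ and blow up the four points. We get a
diffeomorphism of a sphere with four holes. In the blow up coordinates it is
$L^\nu$ near the circle over $0$ and $L^{\nu/3}$ near the other three. Scale the
area form so that the total area is that of $\Sigma$. Identify the circle over $0$
with $\partial D$ by the standard germ. Identify the circles over $q_2,q_1,q_0$
with $\partial D^2,\partial D^1,\partial D^0$ by the standard germs followed by
$\id$, $L^{-\nu/3}$, $L^{-2\nu/3}$ respectively. Extend these identifications
by (M).

The induced map of $\Sigma$ is a translation near $\partial D^2$ and
$\partial D^1$. Near $\partial D^0$ it is $L^\nu$ followed by a translation.
Therefore the formulas in item (2) extend it smoothly to $D$.
\end{proof}

The map $B=\Phi_0^{-1}\Phi_1$ is supported in $D^\circ$, and we regard it as an
element of $\mathcal D$. Define
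$$
D_j=\ka^jD,\qquad \Phi_{j+1}=\Phi_j\,B^{[\ka^j]}\qquad(j\ge0).
$$

\begin{Proposition}\label{cascade}\quad
\begin{enumerate}
\item If $l\ge j$ then $\Phi_l^{3^j}(D_j)=D_j$. The disks $\Phi_l^{-i}(D_j)$,
$0\le i<3^j$, are disjoint, and for these $i$ the map $\Phi_l^{-i}|_{D_j}$ is a
horizontal translation.
\item Every periodic orbit of $\Phi_j$ which misses $D_j^\circ$ is hyperbolic.
\end{enumerate}
\end{Proposition}

\begin{proof}
Both items hold for $j=0$. For $l\ge1$ we have $\Phi_l=\Phi_1$ outside $D^0$ and
$\Phi_l=\Phi_{l-1}^{[\ka]}-\frac12$ on $D^0$. Hence
$\Phi_l^3=\Phi_{l-1}^{[\ka]}$ on $D^0$. Also $\Phi_l^{-1}$ and $\Phi_l^{-2}$
translate $D^0$ horizontally onto $D^1$ and $D^2$. Both items now follow by
induction on $j$, using Proposition~\ref{sea} for the orbits in $\Sigma$.
\end{proof}

\section{Short words for maps with small support.}\label{words}

For $a,b\in C^\infty_c(\re)$ let
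$$
V_a(x,y)=(x,y+a(x)),\qquad U_b(x,y)=(x+b(y),y),\qquad C(a,b)=[V_a,U_b].
$$

\begin{Remark}\label{supp}
Let $v$, $u$ be bijections of a set and let $J$ be the set of points moved by
both. Then $[v,u]$ fixes every point $z\notin J\cup v(J)\cup u(J)$. Indeed, if $z$
is moved by $u$, then $v$ fixes $z$ and $u^{-1}z$. If $z$ is moved by $v$, then $u$
fixes $z$ and $v^{-1}z$.
\end{Remark}

We call $(a,b)$ {\it admissible} if, for some $\beta<1$, both functions are
supported in $[-\beta,\beta]$ and are smaller than $(1-\beta)/2$ in absolute value.
In this case $C(a,b)$ is supported in $Q(1)$ by Remark~\ref{supp}.

\subsection{Approximation by commutators.}

\begin{Lemma}\label{approx}
Let $u\in\mathcal D$ be supported in $D^\circ$ and let $s\ge1$ be an integer. For
every large integer $N$, the map $u$ is a product of at most $N^4$ elements of
$\mathcal D$ supported in $Q(1)$, each of one of the following types:
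\begin{enumerate}
\item $C(a,b)$ with $(a,b)$ admissible and $\|a\|_s,\|b\|_s\le1$;
\item a map $w$ with $|w|_s\le N^{-s}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In this proof $O(N^{-\alpha})$ is a bound in every $C^r$ norm, with constants that
may depend on $r$, $\alpha$, $s$ and $u$. By (S), $u$ is a product of $N$ maps of
the form $\id+O(N^{-1})$, all supported in a fixed square $[-\beta,\beta]^2$ with
$\beta<1$.

Let $w=\id+(w_1,w_2)\in\mathcal D$ be supported in $[-\beta,\beta]^2$, with
$w=\id+O(N^{-\alpha})$ and $\alpha\ge1$. Since $w$ preserves area, the form
$w_1\,dy-w_2\,dx+w_1\,dw_2$ is closed. It has a primitive $K=O(N^{-\alpha})$
supported in the same square, and
$$
w=\id+X_K+O(N^{-2\alpha}).
$$
Expand $K=\sum_{k,l\ge0}c_{kl}\,e_k(x)e_l(y)$ in the real trigonometric basis of
$[-1,1]$. For every $q$ we have $|c_{kl}|\le c_qN^{-\alpha}(1+k+l)^{-q}$. Take
$\chi$ equal to $1$ on $[-\beta,\beta]$ and with support in $]-1,1[$, and let
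$$
a_{kl}=-\sgn(c_{kl})\,|c_{kl}|^{1/2}\chi e_k,\qquad
b_{kl}=|c_{kl}|^{1/2}\chi e_l .
$$
Then $K=-\sum a_{kl}(x)b_{kl}(y)$. For large $N$ all the maps $C(a_{kl},b_{kl})$
are of type (1).

If $m=\|a\|_{r+2}+\|b\|_{r+2}\le1$, Taylor's formula gives
$$
\big\|\,C(a,b)-\id-\big(-a(x)b'(y),\;a'(x)b(y)\big)\big\|_r\le c_r\,m^3 .
$$
Also, if $\sum_i\|v_i\|_r\le c_rN^{-\alpha}$ for every $r$, then the partial
products of the maps $\id+v_i$ are $\id+O(N^{-\alpha})$, and their full product is
$\id+\sum v_i+O(N^{-2\alpha})$. Therefore
$$
W:=\prod_{k,l<N}C(a_{kl},b_{kl})=\id+X_K+O(N^{-3\alpha/2}).
$$
Thus $w=Ww'$, where $w'=\id+O(N^{-3\alpha/2})$ is supported in a fixed, slightly
larger, compact square in $Q(1)$.

Apply this to each of the $N$ factors of $u$, and repeat until the exponent exceeds
$s$. The number of repetitions depends only on $s$. We get at most
$N(c_sN^2+1)\le N^4$ factors.
\end{proof}

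Let $0<\mu\le1$. Let $P\subset\re$ be a finite set such that the intervals
$]c-\mu,c+\mu[$, $c\in P$, are disjoint and contained in $]-1,1[$. If $u$ is
supported in $Q(1)$, the {\it row} $u^{P,\mu}$ is the product of the copies of
$u^{[\mu]}$ translated to the points $(c,0)$, $c\in P$. The map
$u\mapsto u^{P,\mu}$ is a homomorphism and $|u^{P,\mu}|_r\le\mu^{-r}|u|_r$. The next
lemma says that a row of commutators is a single commutator.

\begin{Lemma}\label{row}
If $(a,b)$ is admissible then $C(a,b)^{P,\mu}=C(\hat a,\hat b)$, where
$$
\hat a(x)=\sum_{c\in P}\mu\,a\big((x-c)/\mu\big),\qquad \hat b(y)=\mu\,b(y/\mu).
$$
\end{Lemma}

\begin{proof}
Under the four shears which form $C(\hat a,\hat b)$, the abscissa of a point moves
by less than $\mu(1-\beta)$ in total. So it can meet the support of the term with
index $c$ only if it starts in $]c-\mu,c+\mu[$.
\end{proof}

\subsection{Rescaled commutators.}

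\begin{Lemma}\label{zoom}
There is $g\in\mathcal D$ supported in $D^\circ$, and for every small $\si>0$ there
is an integer $0\le t\le|\log\si|$, with the following property. If $a,b$ are
supported in $[-1,1]$ and $|a|,|b|\le1$, then
\begin{equation}\label{word}
C(a,b)^{[\si]}=e_0\,g^{-t}\,e_1\,g^{2t}\,e_2\,g^{-2t}\,e_3\,g^{2t}\,e_4\,g^{-t}
\end{equation}
with $e_i\in\mathcal D$ supported in $D^\circ$. Moreover, for every $r\ge1$ there is
$\si_r>0$ such that if $\si<\si_r$ and $\|a\|_r,\|b\|_r\le\si^{-1/2}$, then
$|e_i|_r\le\si$ for all $i$.
\end{Lemma}

\begin{proof}
Let $\chi:\re\to[0,1]$ be even, equal to $1$ on $[-\frac18,\frac18]$ and supported in
$[-\frac14,\frac14]$. Let $\xi(x)=x\chi(x)^2$. There is $c>0$ such that
$\xi'\ge-c\sqrt\xi$ on $[0,\infty[$. Let $g^\tau$ be the Hamiltonian flow of
$\xi(x)\xi(y)$, and $g=g^1$. On $Q(\frac18)$ this is the linear flow of $(x,-y)$. Let
$t$ be the largest integer such that
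$$
\eta:=e^t\si\le|\log\si|^{-3}.
$$

\begin{claim}\label{cross}
$g^t\{|y|\le\eta\}\cap g^{-t}\{|x|\le\eta\}\subset[-\si,\si]^2$.
\end{claim}

Consider an orbit with $|y(0)|\le\eta$ and, by symmetry, $x(0)\ge0$. As long as
$|y|\le\frac18$ we have $\dot x=\xi(x)$ and $\dot y=-\xi'(x)y$. If $\xi(x(0))=0$, then
$x$ is constant and $|y|$ does not increase. Otherwise $\xi(x)y$ is constant and
$\frac d{d\tau}\xi(x)^{-1/2}\le c$. In both cases
$$
|y(\tau)|\le\eta\,(1+c\tau)^2<\tfrac18\qquad\text{for }0\le\tau\le2t .
$$
Hence $x$ is nondecreasing on $[0,2t]$. If $x(2t)\le\eta$, the orbit therefore stays in
$Q(\frac18)$. Then $|x(t)|$ and $|y(t)|$ are at most $e^{-t}\eta=\si$. This proves the
claim.

Let $\tilde a(x)=(\si^2/\eta)\,a(x/\eta)$ and $\tilde b(y)=(\si^2/\eta)\,b(y/\eta)$.
Fix a function $\varrho$ equal to $1$ on $Q(0.6)$ and supported in
$Q(0.7)\subset D^\circ$. Let $v$ and $u$ be the time one maps of the Hamiltonians
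$-\varrho\int_0^x\tilde a$ and $\varrho\int_0^y\tilde b$. They move points by
$O(\si^2/\eta)$, and on $Q(0.5)$ they equal $V_{\tilde a}$ and $U_{\tilde b}$. Put
$$
v'=g^{-t}vg^t,\qquad u'=g^tug^{-t}.
$$
On $Q(5\si)$ we have $v'=V_a^{[\si]}$ and $u'=U_b^{[\si]}$. Outside $Q(0.3)$ we have
$v'=v$ and $u'=u$. The same holds for the inverses.

By Claim~\ref{cross}, a point moved by both $v'$ and $u'$ lies in $[-\si,\si]^2$ or
outside $Q(0.5)$. By Remark~\ref{supp}, $[v',u']$ is the identity on
$Q(0.45)-[-2\si,2\si]^2$. On $Q(3\si)$ it equals $C(a,b)^{[\si]}$, which is supported
in $[-2\si,2\si]^2$. Outside $Q(0.4)$ it equals $[v,u]$. Define $e_0$ as $[v,u]^{-1}$
outside $Q(0.4)$ and as the identity on $Q(0.45)$. Then
$C(a,b)^{[\si]}=e_0\,[v',u']$. This is \eqref{word} with
$(e_1,e_2,e_3,e_4)=(v,u,v^{-1},u^{-1})$.

If $\|a\|_r,\|b\|_r\le\si^{-1/2}$, the vector fields which generate $v$ and $u$ have
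$C^r$ norm at most $c_r\si^{3/2}\eta^{-r-1}$. This is $o(\si)$, because
$\eta\ge e^{-1}|\log\si|^{-3}$.
\end{proof}

\section{Smoothing the cascade.}\label{smoothing}

We write $f\sim f'$ if $f$ and $f'$ are conjugate by an area preserving diffeomorphism
of $D$.

\begin{Lemma}\label{spread}
Let $l\ge j>k$ and $m<3^{j-k}$. Let $u_0,\dots,u_m\in\mathcal D$ be supported in
$D_j^\circ$, and let $T_i$ be the translation which agrees with $\Phi_l^{-i3^k}$ on
$D_j$. Then
$$
\Phi_l\,u_0u_1\cdots u_m\ \sim\ \Phi_l\prod_{i=0}^mT_iu_iT_i^{-1}.
$$
The factors of the last product are supported in the disjoint disks
$T_i(D_j)\subset D_k^\circ$.
\end{Lemma}

\begin{proof}
Write $\Phi=\Phi_l$. If $u$ and $\Phi^{-1}w\Phi$ have disjoint supports, then
$$
\Phi uw\ \sim\ w\Phi u=\Phi\,u\,(\Phi^{-1}w\Phi).
$$
By Proposition~\ref{cascade}.(1) we can apply this $m3^k$ times to $w=u_m$. The
resulting factor commutes with all the others. Now apply it $(m-1)3^k$ times to
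$u_{m-1}$, and so on.
\end{proof}

\subsection{The choice of scales.}

Apply Lemma~\ref{approx} to the three maps $B$, $g$ and $g^{-1}$. There is a
nondecreasing function $s(N)\to\infty$ such that, for all large $N$, its conclusion
holds for the three maps with $s=s(N)$. Fix such factorizations.

Choose nondecreasing integers $R_n\ge2$ with $R_n\to\infty$, such that $R_n\le n$ and
$R_n^4\le s(n)$ for large $n$. Define
$$
k_0=1,\quad k_{n+1}=R_nk_n,\qquad j_n=k_{n-1}+k_{n-2},\qquad
N_n=\lceil e^{k_{n-2}/5}\rceil .
$$
From now on $n$ is large. Then
\begin{equation}\label{scales}
k_n/j_n\to\infty,\qquad k_{n-2}\ge2^{n-2},\qquad k_{n+1}\le R_n^3\,k_{n-2},\qquad
s(N_n)\ge R_n^4 .
\end{equation}

Let $T_{n,i}$, $0\le i<3^{k_{n-2}}$, be the translations of Lemma~\ref{spread} for
$(l,j,k)=(k_n,j_n,k_{n-1})$. Let $g_n=g^{[\ka^{j_n}]}$. A {\it pattern of level $n$} is
a map of the form
$$
\prod_i T_{n,i}\,g_n^{\,\epsilon_i}\,T_{n,i}^{-1},\qquad\epsilon_i\in\{-1,0,1\}.
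$$
It is supported in $D_{k_{n-1}}^\circ$. In the next proposition it is essential that
the signs do not depend on $Z$.

\begin{Proposition}\label{key}
For every large $n$ there are $m_n<3^{k_{n-2}}$ and signs
$\epsilon_{n,i}\in\{-1,0,1\}$, $0\le i<m_n$, with the following property. For every
pattern $Z$ of level $n+1$ we can write
$$
\Phi_{k_n}^{-1}\,\Phi_{k_{n+1}}\,Z=u_{n,0}\,u_{n,1}\cdots u_{n,m_n-1},
$$
where the $u_{n,i}\in\mathcal D$ are supported in $D_{j_n}^\circ$ and
\begin{enumerate}
\item $u_{n,i}=g_n^{\,\epsilon_{n,i}}$ if $\epsilon_{n,i}\ne0$;
\item for each $r$, $\max\{|u_{n,i}|_r:\epsilon_{n,i}=0\}\to0$ as $n\to\infty$,
uniformly in $Z$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The map $\Phi_{k_n}^{-1}\Phi_{k_{n+1}}$ is the product of the $B^{[\ka^k]}$ with
$k_n\le k<k_{n+1}$. Since the $T_{n+1,i}$ are horizontal and $j_{n+1}-k_n=k_{n-1}$,
there are sets $P_\pm$ such that
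$$
Z=\big(g^{P_+,\mu}\,(g^{-1})^{P_-,\mu}\big)^{[\ka^{k_n}]},\qquad\mu=\ka^{k_{n-1}}.
$$
So we have a product of at most $k_{n+1}+2$ maps $(u^{P,\mu})^{[\ka^k]}$, where
$u\in\{B,g,g^{-1}\}$,
$$
k_n\le k<k_{n+1},\qquad \mu\ge\ka^{k_{n-1}},\qquad \mu\,\ka^k\ge\ka^{k_{n+1}}.
$$
Replace each $u$ by its factorization with $N=N_n$. Fix $r\ge1$, and let $n$ be so
large that $s(N_n)\ge r$.

A factor $w$ of type (2) gives the letter $(w^{P,\mu})^{[\ka^k]}$, to which we assign
the sign $0$. It is supported in $Q(\ka^{k_n})\subset D_{j_n}^\circ$. By
\eqref{scales},
$$
\big|(w^{P,\mu})^{[\ka^k]}\big|_r\le5^{\,rk_{n+1}}N_n^{-s(N_n)}
\le\exp\big(k_{n-2}\,(rR_n^3\log5-R_n^4/5)\big)\longrightarrow0 .
$$

By Lemma~\ref{row}, a factor of type (1) gives a map $C(\hat a,\hat b)^{[\ka^k]}$. Here
$\hat a,\hat b$ are supported in $[-1,1]$, are bounded by $1$, and have $C^r$ norm at
most $5^{\,rk_{n-1}}$. Let $\si=\ka^{k-j_n}$. For large $n$ we have $\si<\si_r$ and
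$5^{\,rk_{n-1}}\le\si^{-1/2}$. Apply Lemma~\ref{zoom} and rescale \eqref{word} by
$\ka^{j_n}$. We get $8t\le8k_{n+1}\log5$ letters $g_n^{\pm1}$, and five letters to which
we assign the sign $0$. These five satisfy
$$
\big|e_i^{[\ka^{j_n}]}\big|_r\le\ka^{-rj_n}\si\le\ka^{\,k_n-(r+1)j_n}\longrightarrow0 .
$$

The integer $t$ depends only on $\si$. Hence the sequence of signs does not depend on
$P_\pm$. Its length is at most $(k_{n+1}+2)\,N_n^4\,(8k_{n+1}\log5+5)$. This is less
than $3^{k_{n-2}}$ for large $n$, because $e^{4/5}<3$, $k_{n+1}\le n^3k_{n-2}$ and
$k_{n-2}\ge2^{n-2}$.
\end{proof}

\subsection{The disk and the sphere.}

\begin{Theorem}\label{disk}
There is a $C^\infty$ area preserving diffeomorphism $f$ of $D$ all of whose periodic
points are hyperbolic. It equals $\Phi_1$ outside a compact subset of $D_1^\circ$.
\end{Theorem}

\begin{proof}
Fix a large $n_0$. For $n\ge n_0$ let $Z_n$ be the pattern of level $n$ with the signs
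$\epsilon_{n,i}$. Let $u_{n,i}$ be the letters given by Proposition~\ref{key} for
$Z=Z_{n+1}$, and put
$$
E_n=\prod_{i:\ \epsilon_{n,i}=0}T_{n,i}\,u_{n,i}\,T_{n,i}^{-1}.
$$
Let $S_n=T_{n,m_n}$. The maps $Z_n$ and $E_n$ are the identity on the disk
$S_n(D_{j_n})$, and we use this disk for the next level. Define
$$
Y_n=\prod_{l\ge n}(S_n\cdots S_{l-1})\,E_l\,(S_n\cdots S_{l-1})^{-1}.
$$
All the disks $T_{l+1,i}(D_{j_{l+1}})$ lie in $D_{k_l}\subset D_{j_l}^\circ$. It follows
that the factors of this product have disjoint supports. They are translates of the
$E_l$, and $|E_l|_r\to0$ for every $r$. So the product converges in every $C^r$ norm.
The limit has Jacobian $1$ and compact support in $D_{k_{n-1}}^\circ$. Hence
$Y_n\in\mathcal D$, and
$$
Y_n=E_n\,S_nY_{n+1}S_n^{-1}.
$$

Let $f_n=\Phi_{k_n}Z_nY_n$. By Proposition~\ref{key} and Lemma~\ref{spread},
$$
f_{n+1}=\Phi_{k_n}\,u_{n,0}\cdots u_{n,m_n-1}\,Y_{n+1}
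\ \sim\ \Phi_{k_n}\,Z_nE_n\,S_nY_{n+1}S_n^{-1}=f_n .
$$
Thus $f:=f_{n_0}$ is smoothly conjugate to every $f_n$.

Write $k=k_{n-1}$. The map $f_n$ is the composition of $\Phi_k$ with a diffeomorphism
supported in $D_k^\circ$. By Proposition~\ref{cascade}.(1), a periodic orbit of $f_n$
with period less than $3^k$ misses $D_k$. Near such an orbit $f_n=\Phi_k$, so the orbit
is hyperbolic by Proposition~\ref{cascade}.(2). Since $n$ is arbitrarily large, every
periodic orbit of $f$ is hyperbolic.
\end{proof}

\begin{Corollary}\label{sphere}
There is a $C^\infty$ area and orientation preserving diffeomorphism of $S^2$ all of
whose periodic points are hyperbolic.
\end{Corollary}

\begin{proof}
Glue two copies of $(D,f)$ along their boundaries by $(I,\theta)\mapsto(-I,-\theta)$.
This map preserves $dI\wedge d\theta$ and commutes with $L^\nu$.
\end{proof}

We will need versions of $f$ which are arbitrarily slow on the boundary.

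\begin{Proposition}\label{slow}
There is $C_0>0$ with the following property. For $0<\la\le\nu/4$ there is a time
dependent Hamiltonian with compact support in $D^\circ$, with gradient and Hessian
bounded by $C_0$, whose time one map $B_\la$ is such that all the periodic points of
$\Lambda^\la B_\la$ are hyperbolic.
\end{Proposition}

\begin{proof}
Apply (S) to $\Phi_0^{-1}f$. We see that $f$ is the time one map of a time dependent
Hamiltonian which equals $2\nu I\sin\theta$ on a collar $0\le I\le I_0$. We take the
collar inside $\Sigma$, and so thin that Proposition~\ref{sea}.(3) describes the cones
in it. Let $I_1=e^{-2\nu}I_0/2$.

For $0\le\la\le\nu/4$ choose a convex function $k_\la$ on $[-I_1,I_0]$, equal to
$\la(I+I_1)$ near $-I_1$ and to $\nu I$ for $I\ge I_1$. We do this for $\la=0$ and
$\la=\nu/4$, and interpolate linearly. On the larger disk $\{I\ge-I_1\}$, replace the
Hamiltonian in the collar by $2k_\la(I)\sin\theta$.

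If $\la>0$, the coordinate $J=k_\la(I)/\nu$ identifies this disk with $D$. In the
coordinates $(J,\theta)$ the new vector field is \eqref{neck} multiplied by $k_\la'$,
which is a positive nondecreasing function of $J$. An orbit segment of duration one
which meets $\{J\le I_1\}$ stays in the collar. By Lemma~\ref{katok}, the new time one
map still strictly preserves the cone field in the interior of $\Sigma$. It equals $f$ on
the disks $D^i$ and $L^\la$ near the boundary. So its periodic points are hyperbolic.

Rescale the larger disk to $D$ by a homothety, and write the new map as
$\Lambda^\la B_\la$. Then $B_\la$, $0\le\la\le\nu/4$, is a smooth family supported in a
fixed compact subset of $D^\circ$. Join the identity to $B_0$ using (S), and then follow
this family.
\end{proof}

\section{A linked twist map with half a backward turn.}\label{block}

In this section we construct a time periodic Hamiltonian on the plane
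$\C\ni\zeta$ whose Hessian is larger than $-2\pi$. Its time one map is a perturbation of
a linked twist map (cf.~\cite{Woj}). The result is stated in Proposition~\ref{plane}.

\subsection{Two round twists.}\label{twists}

Let $\Gamma$ be the circle $|\zeta|=R$, where $R$ is large. Near $\Gamma$ use the
symplectic coordinates
$$
s=R\arg\zeta,\qquad y=(R^2-|\zeta|^2)/2R .
$$
Let $(\rho,\alpha)$ be polar coordinates in the $(s,y)$-plane.

Fix an integer $m$ with $2\pi m\ge C_0$. Choose $\rho_0>1$ and a smooth function
$\Omega(\rho)$ such that
$$
\Omega=2\pi m\ \text{ on }[0,1],\quad \Omega'<0\ \text{ on }]1,\rho_0[,\quad
\Omega=0\ \text{ on }[\rho_0,\infty[,\quad(\rho\,\Omega)'\ge-1 .
$$
For this it is enough to let $\rho\,\Omega$ bend concavely after $\rho=1$ and then
decrease slowly to $0$. The Hamiltonian $-\int_\rho^\infty r\,\Omega(r)\,dr$ generates
the flow $\dot\alpha=-\Omega(\rho)$. Its Hessian in $(s,y)$ has eigenvalues $\Omega$ and
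$(\rho\,\Omega)'$.

The disk $\rho<1$ contains the two closed disks of radius $\frac14$ centered at
$(s,y)=(0,\pm\frac12)$. Make a second copy of this Hamiltonian and of these disks using
$\zeta\mapsto-\zeta$, that is, $s\mapsto s+\pi R$. We call the four small disks the
{\it holes}. Two of them are inside $\Gamma$ and two are outside.

Let $0<\ve\le\nu/8$. Place rescaled copies of the isotopy of Proposition~\ref{slow} in
the two outer holes, with $\la=\ve$, and in one inner hole, with $\la=2\ve$. Compose this
isotopy on the left with the flow of the two twists. Let $H^1_t$ be the Hamiltonian of
the composition, and $\Xi_1$ its time one map.

On $\rho\le1$ the twist is a rigid rotation, and rescaling does not change Hessians. So
in the coordinates $(s,y)$ the Hessian of $H^1_t$ is at least $2\pi m-C_0\ge0$ there,
and at least $-1$ everywhere. As $R\to\infty$ the chart $(s,y)$ becomes $C^2$ close to
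an isometry on $\rho\le\rho_0$. We fix $R$ so large that, in the Euclidean coordinate
$\zeta$ and for all $\ve$,
\begin{equation}\label{h1}
D^2H^1_t\ge-2 .
\end{equation}

\subsection{Flat coordinates.}

On the annulus $\mathcal A=\{1\le\rho\le\rho_0\}$ put
\begin{equation}\label{pq}
p=\pi\rho^2-\tfrac\pi8,\qquad q=\tfrac{\alpha}{2\pi}-\tfrac14 .
\end{equation}
Then the area form is $dp\wedge dq$, and $\Gamma\cap\mathcal A=\{q=\pm\frac14\}$. Let
$[p_1,p_2]$ be the range of $p$. Define $b$ by $b/2-p_2=\pi R^2-\pi\rho_0^2$.

Let $\Pi$ be the quotient of the torus $\re/2b\Z\times\re/\Z$ by
$(p,q)\mapsto(-p,-q)$, with fundamental domain $0\le p\le b$. It is a sphere with four
cone points, given by $p\in\{0,b\}$, $q\in\{0,\frac12\}$. The involution
$\iota(p,q)=(p+b,q)$ of $\Pi$ fixes the two regular points $(\frac b2,0)$ and
$(\frac b2,\frac12)$. Near the second one let $Z=(p-\frac b2)+i(q-\frac12)$.

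Give $\Pi-\{Z=0\}$ the area form $dp\wedge dq/\psi$. Here $\psi=1$ outside
$\{|Z|<\frac1{20}\}$, and in this disk $\psi$ is a nondecreasing function of $|Z|$ equal
to $|Z|^4$ for $|Z|\le r$, where $r$ is small. We choose $\psi$ so that
\begin{equation}\label{area}
\text{area}\,(\Pi-\{|Z|<r\})+\tfrac\pi4=\pi r^{-2}.
\end{equation}
This is possible because, as $\psi$ varies, the left side ranges from a bounded quantity
to one of order $r^{-4}$. Let $\Pi^*$ be $\Pi-\{Z=0\}$ with the four cone points blown up.

\begin{claim}\label{chart}
There is an area preserving diffeomorphism from $\Pi^*$ onto the plane minus the
interiors of the holes, such that:
\begin{enumerate}
\item It conjugates $\iota$ to $\zeta\mapsto-\zeta$, and it is given by \eqref{pq} on
$\mathcal A$.
\item It sends $\{q=\pm\frac14\}$ to $\Gamma$, and along $\Gamma$ the vector
$\partial_q$ is parallel to $\partial_y$.
\item It is a standard germ at each blow up, and $\zeta=\pm1/Z$ near $Z=0$.
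\end{enumerate}
\end{claim}

\begin{proof}
Item (1) defines the map near $\{p_1\le p\le p_2\}$ and near its image by $\iota$. Extend
it equivariantly to a neighborhood of the four remaining arcs of the curve
$\{q=\pm\frac14\}$, so that item (2) holds. Reparametrize the segments
$p=\text{const}$ issuing from the curve to make the Jacobian equal to $1$.

Six complementary regions remain. Four of them are blown up disks with area
$p_1/2=\frac\pi2-\frac\pi{16}$, which is the area of a unit half disk minus a hole. The
region around $(\frac b2,0)$ has area $b/2-p_2$, which is the area inside $\Gamma$ and
outside the two twists. At its center we prescribe a linear germ. For the region around
$Z=0$ we prescribe the germ $\zeta=1/Z$. It preserves area, and by \eqref{area} the
remaining areas agree. Now apply (M) in the quotients by the involutions, and lift.
\end{proof}

We use $(p,q)$ as coordinates outside the holes. Tangent vectors $(\delta p,\delta q)$
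are defined up to sign. Hamilton's equations are $\dot p=\psi H_q$, $\dot q=-\psi H_p$.
Outside the holes,
$$
D\Xi_1=\begin{pmatrix}1&0\\ \gamma(p)&1\end{pmatrix}.
$$
The function $\gamma$ is even and $b$-periodic. It is positive in the interior of
$\pm\mathcal A$ and zero elsewhere.

\subsection{A slow flow.}

Choose an even $b$-periodic function $W_1(p)$ with $W_1(b/2)=0$, such that $W_1''=1$
outside a compact subset of $\{\gamma>0\}$. Choose an even $\frac12$-periodic function
$W_2(q)$ such that $W_2=q^2/2$ for $|q|\le\frac18$ and $W_2''=\frac12$ near
$q=\frac14$. Let
$$
W=W_2(q)-W_1(p),\qquad W_3(q)=\tfrac12\dist(q,\tfrac12\Z)^2-W_2(q).
$$
In coordinates centered at a cone point or at $Z=0$, we have $W=\frac12(q^2-p^2)$ up to a
constant. A rotation by $\pi/4$ turns this function into $xy$, and turns the cone
$$
\mathcal C=\{\delta p\,\delta q\ge0\}
$$
into the cone of Lemma~\ref{katok}. Therefore the flow of $W$ is $L^\tau$ near the
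boundary of each hole. Extend $W$ to the holes, as an even function of $\zeta$, so that
its flow there is a rescaled copy of $\Lambda^\tau$. Now $W$ is smooth on $\C$, and
$W=-\frac12\RE\zeta^{-2}$ near infinity. Let $\phi^\tau$ be its flow.

The function $W_3$ vanishes outside the band
$\mathcal B=\{\dist(q,\frac12\Z)>\frac18\}$, which is a bounded neighborhood of $\Gamma$.
We extend it by zero to the holes. It is constant on $\Gamma$ and has a corner there. Let
$W_3^+$ and $W_3^-$ be its restrictions to the inside and to the outside of $\Gamma$,
extended slightly across $\Gamma$ as quadratic polynomials in $q$.

\subsection{The half turn.}

Consider the Hamiltonians
$$
H^+_t(\zeta)=\tfrac\pi2(R^2-|\zeta|^2)+\ve\,W_3^+(e^{-\pi it}\zeta),\qquad
H^-=\ve\,W_3^- ,
$$
inside and outside $\Gamma$ respectively. The time one map of $H^-$ is the shear
$(p,q)\mapsto(p+\ve W_3'(q),q)$. The time one map of $H^+$ is the same shear followed by
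$\iota$. The difference $\Delta=H^+_t-H^-$ vanishes on $\Gamma$, and near $\Gamma$ we have
$\Delta=(\pi R+O(\ve))\,y$.

Let $\mu$ be a smooth convex function with $\mu(x)=\max(x,0)$ for $|x|\ge1$. For a small
$\eta>0$, to be chosen after $\ve$, define
$$
H^2_t=H^-+\eta\,\mu(\Delta/\eta)
$$
near $\Gamma$. Outside the {\it layer} $|y|\le\eta$ this equals $H^+_t$ or $H^-$, and we
extend it accordingly. Let $\Xi_2$ be its time one map. Below, the constants in
$O(\cdot)$ do not depend on $\ve$ or $\eta$. Near $\Gamma$,
$$
D^2H^2_t=\mu'\,D^2H^+_t+(1-\mu')\,D^2H^-+\eta^{-1}\mu''\,d\Delta\otimes d\Delta ,
$$
with $0\le\mu'\le1$. Hence, for small $\ve$, on the whole plane
\begin{equation}\label{h2}
D^2H^2_t\ge-\pi-O(\ve)\ge-3.2,\qquad dH^2_t=O(1).
\end{equation}

\begin{claim}\label{layer}
Let $\ve$ and $\eta$ be small. An orbit of $H^2$ of duration one which meets the layer
stays in $|y|\le2\eta$. Along it, a tangent vector which starts with
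$0<\delta s\le\delta y/\eta$ ends with $\delta s>0$ and $\delta y>0$.
\end{claim}

\begin{proof}
Write $H=H^2_t$ in the coordinates $(s,y)$, where $\frac\pi2(R^2-|\zeta|^2)=\pi Ry$. The
functions $W_3^\pm$ are constant on $y=0$. So the first two $s$-derivatives of $H^\pm$
and $\Delta$ are $O(\ve|y|)$. In particular $\dot y=O(\ve|y|)$, which gives the first
assertion. On $|y|\le2\eta$ we get
$$
H_{ss}=O(\ve\eta),\qquad H_{sy}=O(\ve),\qquad H_{yy}=O(1/\eta).
$$
Along $\Gamma$ we have $q_s=0$ and, by Claim~\ref{chart}.(2), $p_y=0$. Differentiating
$p_sq_y-p_yq_s=1$ with respect to $y$ gives $q_{yy}=0$ on $\Gamma$. Thus
$\partial_y^2W_3^\pm=\frac12q_y^2>0$ on $\Gamma$, and so $H_{yy}>0$ on $|y|\le2\eta$.

The variational equation is
$$
\delta\dot s=H_{sy}\,\delta s+H_{yy}\,\delta y,\qquad
\delta\dot y=-H_{ss}\,\delta s-H_{sy}\,\delta y .
$$
Normalize $\delta y(0)=1$ and let $u=\eta\,\delta s$. Then $\dot u=O(|u|+|\delta y|)$ and
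$\delta\dot y=O(\ve)(|u|+|\delta y|)$. Hence $\delta y=1+O(\ve)>0$ throughout. The first
equation then shows that $\delta s$ stays positive.
\end{proof}

Let $\mathcal C'$ be the cone obtained from $\mathcal C$ by moving both edges outwards by
the angle $\ve^2$. Consider the cone field which equals $\mathcal C'$ on $\mathcal B$ and
$\mathcal C$ at the other points outside the holes.

\begin{claim}\label{cones}
If $\ve$ is small, and then $\eta$ is small, the map $F'=\Xi_2\,\phi^\ve\,\Xi_1$ strictly
preserves this cone field. The union of the holes is invariant, and the periodic points in
it are hyperbolic.
\end{claim}

\begin{proof}
Each outer hole is invariant, and on it $F'$ is a copy of $\Lambda^\ve B_\ve$. The inner
holes are exchanged, and their return map is a copy of $\Lambda^{2\ve}B_{2\ve}$. So the
last assertion follows from Proposition~\ref{slow}.

On $|Z|\le\frac1{10}$ we have $F'=\phi^\ve$, and Lemma~\ref{katok} applies. At the other
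points outside the holes, $\psi=1$ along the relevant orbit of $\phi$, and
\begin{equation}\label{mat}
D(\phi^\ve\Xi_1)=
\begin{pmatrix}1+\ve\gamma W_2''&\ve W_2''\\ \gamma+\ve W_1''&1\end{pmatrix}+O(\ve^2).
\end{equation}
By the choice of $W_1$, we have $\gamma+\ve W_1''\ge\ve$ for small $\ve$. Observe that a
matrix whose entries are $O(1)$ and at least $\ve/4$ sends $\mathcal C'$ strictly into
$\mathcal C$.

Suppose that the subsequent orbit of $H^2$ misses the layer. Then
$D\Xi_2=\left(\begin{smallmatrix}1&\ve W_3''\\0&1\end{smallmatrix}\right)$, where
$W_3''=1-W_2''$ is evaluated at distance $O(\ve)$ from the point used in \eqref{mat}. So
$$
DF'=\begin{pmatrix}1+\ve\gamma&\ve\\ \gamma+\ve W_1''&1\end{pmatrix}+O(\ve^2),
$$
and this matrix sends $\mathcal C'$ strictly into $\mathcal C$.

Suppose that the orbit meets the layer. Then $W_2''=\frac12$ in \eqref{mat}. So this
matrix sends $\mathcal C'$ to vectors for which $\delta p/\delta q$ lies in a compact
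subset of $]0,\infty[$ that does not depend on $\eta$. On $|y|\le2\eta$, the cones
$\mathcal C$ and $\{\delta s\,\delta y\ge0\}$ differ by an angle $O(\eta)$. For small
$\eta$, Claim~\ref{layer} applies, and the final vector lies in the interior of
$\mathcal C'$, at a point of $\mathcal B$.
\end{proof}

We collect what will be needed.

\begin{Proposition}\label{plane}
There are a smooth 1-periodic Hamiltonian $H_t$ on $\C$, with time one map $F$, and
numbers $\ve,r_*>0$ such that:
\begin{enumerate}
\item $D^2H_t\ge-6$.
\item $H_t=-\frac\ve2\RE\zeta^{-2}$ for $|\zeta|\ge r_*$.
\item There is a compact invariant set $K\subset\{|\zeta|<r_*\}$ in which all the periodic
points of $F$ are hyperbolic.
\item $\C-K$ has a strictly $F$-invariant cone field. For $|\zeta|\ge r_*$ it is
$\{\delta p\,\delta q\ge0\}$, where $p+iq=1/\zeta$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Run the isotopy of $H^2$ during $]0,0.6[$ with speed at most $1.7$, and then that of $H^1$
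during $]0.6,1[$ with speed at most $2.6$. The speeds are bump functions with integral
one. By \eqref{h1} and \eqref{h2}, the resulting compactly supported Hamiltonian $H^3_t$
satisfies $D^2H^3_t\ge-5.5$ and $dH^3_t=O(1)$. For $0\le t\le1$ let
$$
H_t=\ve W+H^3_t\circ\phi^{-\ve t}.
$$
This extends periodically in $t$. Since $\phi^{-\ve t}=\id+O(\ve)$ in the $C^2$ norm, we
have $D^2H_t\ge-5.5-O(\ve)\ge-6$. The time one map is
$F=\phi^\ve\,\Xi_1\Xi_2=\Xi_2^{-1}F'\,\Xi_2$. Let $K$ be the union of the holes, and pull
back the cone field of Claim~\ref{cones} by $\Xi_2$.
\end{proof}

\section{Energy levels without elliptic orbits.}\label{final}

\begin{Theorem}\label{main}\quad
\begin{enumerate}
\item There is a compact $C^\infty$ convex hypersurface in $\re^4$, with positive definite
second fundamental form, all of whose closed characteristics are hyperbolic. It can be taken
arbitrarily $C^1$ close to a round sphere.
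\item There is a $C^\infty$ Finsler metric on $S^2$, not necessarily reversible, all of
whose closed geodesics are hyperbolic.
\end{enumerate}
\end{Theorem}

\begin{proof}
We treat both cases together. In the first, let $E=\pi|z|^2$ on $\C^2$ and $E_0=1$. In the
second, let $E$ be $2\pi$ times the norm on the cotangent bundle of the unit sphere, and
$E_0=2\pi$. The flow of $E$ is a free action of $\re/\Z$ on $M_0=\{E=E_0\}$. The quotient
map $\varpi:M_0\to S$ has as base a round sphere of area $a=1$ or $a=4\pi$. Its area form
$\omega_0$ is the reduced symplectic form.

Call a tangent vector to a hypersurface {\it relevant} if we are in the first case, or if it
is tangent to a fiber of $T^*S^2$. The relevant vectors of $M_0$ satisfy
\begin{equation}\label{round}
D^2E(v,v)=2\pi|v|^2,\qquad|\varpi_*v|\le|v| .
\end{equation}
Indeed, the Hopf map is a Riemannian submersion, and turning a great circle by some angle
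about one of its points moves its pole by the same angle.

Fix $o\in S$. On $S$ let $A\in[0,a]$ be the area of the cap centered at $o$, let $\varphi$
be the longitude, and let $\zeta=\sqrt{A/\pi}\,e^{i\varphi}$. Then $\zeta$ is a symplectic
chart whose derivative at $o$ is an isometry. Trivialize the bundle over
$S_0=\{A\le a/4\}$, with fiber coordinate $t\in\re/\Z$. Choose a connection form
$\vartheta$ equal to $dt$ over $S_0$, and write $d\vartheta=\varpi^*\beta$. By the
equivariant coisotropic neighborhood theorem (see \cite[\S30]{CdS}), a neighborhood of $M_0$
is identified with $M_0\times\,]E_0-c,E_0+c[$, with $E$ as second coordinate and with
symplectic form
$$
\varpi^*\omega_0-d\big((E-E_0)\,\vartheta\big).
$$
We regard functions on $M_0$ as functions on this neighborhood.

{\it The hypersurface.}
Choose a smooth convex function $k$ on $]0,a]$, with $k'<0$, equal to $1/A$ for $A\le a/4$
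and to a positive multiple of $a-A$ near $a$. Then $Z=\sqrt{\pi k(A)}\,e^{-i\varphi}$ is a
smooth chart on $S-\{o\}$, equal to $1/\zeta$ on $S_0$. Write $Z=p+iq$. We have
$\omega_0=dp\wedge dq/\psi$, where $\psi=\pi^2|k'(A)|$ is a nondecreasing function of
$|Z|$. Let $G=\frac12(q^2-p^2)$.

Take $H_t$ from Proposition~\ref{plane}. For a small $\si>0$ put $\delta=\ve\si^4$, and
define $\mathcal H:M_0\to\re$ by
$$
\mathcal H=\si^2H_t(\zeta/\si)\quad\text{over }S_0,\qquad
\mathcal H=\delta\,G\quad\text{over }U=S-\{|\zeta|<\si r_*\}.
$$
The two formulas agree over $S_0\cap U$. Let $M=\{E+\mathcal H=E_0\}$. It is a graph over
$M_0$, and it tends to $M_0$ in the $C^1$ topology as $\si\to0$.

{\it Convexity.}
We take Hessians in the linear coordinates of $\C^2$, or of a fiber of $T^*S^2$. Over
$S-S_0$ we have $D^2\mathcal H=O(\delta)$. The derivatives of $H$ in $(t,\zeta)$ up to order
two are bounded. So over $S_0$ the chain rule gives
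$$
D^2\mathcal H(v,v)=D^2H_t(\zeta/\si)\big(d\zeta(v),d\zeta(v)\big)+O(\si)|v|^2 .
$$
Since $D^2H_t$ tends to zero at infinity, the first term tends to zero uniformly outside any
fixed neighborhood of $\varpi^{-1}(o)$. By \eqref{round} and Proposition~\ref{plane}.(1),
the relevant vectors of $M$ satisfy
$$
D^2(E+\mathcal H)(v,v)\ge(2\pi-6-o(1))\,|v|^2\qquad\text{as }\si\to0 .
$$
This is positive for small $\si$. In the first case $M$ is a closed connected hypersurface
with positive definite second fundamental form, so it is convex. In the second case $M$ meets
each fiber in a curve of positive curvature around the origin. Hence it is the unit cotangent
bundle of a Finsler metric, and its characteristics are the geodesics.

{\it Hyperbolicity.}
Identify $M$ with $M_0$. The symplectic form restricts to
$\varpi^*\omega_0+d(\mathcal H\vartheta)$. Let $Y$ span its kernel, with $\vartheta(Y)=1$.
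Over $S_0$ we have $\dot t=1$, and $\zeta/\si$ follows the Hamiltonian flow of $H_t$. Over $U$
the field $Y$ projects to the autonomous vector field $X$ given by
$$
i_X(\omega_0+\delta G\beta)=\delta\,dG .
$$

Over $U$, identify $TM/\re Y$ with $TS$ by $w\mapsto n=\varpi_*w-\vartheta(w)X$. Along the
linearized flow, both $\varpi_*w$ and $X$ solve the variational equation of $X$, and
$\frac{d}{d\tau}\vartheta(w)=d\vartheta(Y,w)=\beta(X,n)$. Therefore, in the chart $Z$,
$$
\dot n=DX\,n-\beta(X,n)\,X .
$$
On $S_0\cap U$ we have $\beta=0$, so this is exactly the variational equation of
$\delta X_G$. On $S-S_0$, whose closure is a fixed compact subset of the chart, it differs
from that equation by $O(\delta^2)|n|$. By the inequality in Lemma~\ref{katok}, for small
$\si$ the product of the two components of $n\ne0$ strictly increases. So the cone field of
Proposition~\ref{plane}.(4) extends over $U$, and it is strictly preserved along every orbit
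segment over $U$.

Let $\gamma$ be a closed characteristic. If it lies over $S_0$, it corresponds to a periodic
orbit of $F$, and it is hyperbolic by Proposition~\ref{plane}. If it lies over $U$, it is
hyperbolic by the previous paragraph.

Consider the remaining case. For small $\si$, an orbit segment of duration one which leaves
$\varpi^{-1}(S_0)$ lies over $U$. So we can cut $\gamma$, at points over $S_0$ with $t=0$,
into arcs of two kinds: arcs over $U$, and arcs of duration one over $S_0$, which are given by
$F$. The latter do not correspond to points of $K$, because orbits through the invariant set
$K$ stay over $S_0$. Each arc sends the cone at its initial point strictly into the cone at its
final point. Hence the linear return map of $\gamma$ sends a cone strictly into itself, and
$\gamma$ is hyperbolic.
\end{proof}

\begin{Remark}
The round sphere allows a backward rotation of $2\pi$ in each period, and the half turn uses a
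little more than $\pi$. A centrally symmetric version of the construction would need two half
turns in each period, and they do not fit. This agrees with the theorem of~\cite{DDE}.
\end{Remark}

\end{document}
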